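\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Global weak solutions of the Whitham equation\\ beyond wave breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weakly dispersive perturbations of Burgers' equation,
\[
\partial_t u+\partial_x\tfrac12u^2+\cL u=0,
\]
a class that contains the Whitham equation and the fractional KdV equations $\cL=\partial_x|D|^{\alpha}$ for all $-1<\alpha<0$. Smooth solutions of these equations can break in finite time. Using a Howarth--K\'arm\'an--Monin identity, we prove that every $L^2$ datum on the line or the circle has a global weak solution satisfying the local energy inequality. For the Whitham and fractional KdV equations these solutions are bounded at positive times. On the circle they enter a ball that does not depend on the datum, and we find their sharp Besov regularity.
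\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\partial_t u+\partial_x\frac12u^2+\cL u=0,\qquad u(0)=u_0\in L^2(X),
\end{equation}
where $X=\R$ or $X=\T=\R/\mathbb Z$. On $\T$ we always take $u_0$ with mean zero, which can be arranged by a Galilean transformation. The dispersive term is
\begin{equation}\label{defL}
\cL f(x)=\int_0^\infty k(z)\big(f(x+z)-f(x-z)\big)\,dz,
\end{equation}
and our standing assumption on the real kernel $k$ is
\begin{equation}\label{theta}
\theta(h):=\int_0^\infty\min\{z,h\}\,|k(z)|\,dz<\infty\qquad\text{for }h>0.
\end{equation}
The function $\theta$ is nondecreasing, and $\theta(h)\to0$ as $h\to0$. For the regularity results we also assume that, for some $\Lambda>0$ and $\beta\in(0,1)$,
\begin{equation}\label{beta}
\theta(h)\le\Lambda h^\beta\qquad\text{for all }h>0.
\end{equation}
Both conditions are preserved by dilations, so the choice of period plays no role.

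The main example is the equation introduced by Whitham \cite{Whi67},
\[
\cL=\partial_x\Big(\frac{\tanh|D|}{|D|}\Big)^{1/2},\qquad D=-i\partial_x .
\]
It combines the full dispersion relation of water waves with the shallow water nonlinearity, and was designed to capture the breaking and peaking that the KdV equation misses. Here $\cL f=K*\partial_xf$ for an even kernel $K$ with $|K'(z)|\le C|z|^{-3/2}$ (see \cite{EW19}). Thus $k=-K'$ satisfies \eqref{beta} with $\beta=\frac12$. The second example is the fractional KdV equation, $\cL=\pm\partial_x|D|^\alpha$ with $-1<\alpha<0$. In this case $k$ is a multiple of $z^{-2-\alpha}$, and \eqref{beta} holds with $\beta=-\alpha$.

Much is known about how smooth solutions end. Wave breaking, in which the slope blows up while the solution stays bounded, was proved for regular kernels in \cite{CE98} and for the Whitham equation by Hur \cite{Hur17}; see also \cite{SW22}. Singularities form throughout the range $-1<\alpha<0$ \cite{CCG10,OP24}, and the highest Whitham wave is cusped \cite{EW19}. It is natural to ask whether a solution can be continued after it breaks.

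Global weak solutions have been constructed on both sides of this range. For $\alpha>\frac12$, the dispersion provides compactness through the Hamiltonian \cite{Sau79} or through local smoothing \cite{GV91}. When $\cL$ is bounded on $L^2$, it can be treated as a source term in Burgers' equation. This was done by Bressan and Nguyen \cite{BN14} for the Burgers--Hilbert equation ($\alpha=-1$), by Grunert and Nguyen \cite{GN16} for the Burgers--Poisson equation, and by M\ae hlen and Xue \cite{MX23} for $k\in L^1$. These are the closest results to ours. For $-1<\alpha<0$ the linear flow has no local smoothing, while $\cL$ has positive order, so neither argument applies. We refer to \cite{LPS14,KLPS18} for surveys of the Cauchy problem. To our knowledge, global existence of weak solutions has remained open for the Whitham equation and for every $\alpha\in(-1,0)$, even for general smooth data.

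We prove it here for every kernel satisfying \eqref{theta} and every $u_0\in L^2(X)$ (Theorem \ref{thm:exist}). The method is the one used by Novack and Yan \cite{NY22} for a smectic energy. One regards the problem as a forced Burgers equation and applies a Howarth--K\'arm\'an--Monin identity with a coercive flux. This bounds the increments $\delta_hu=u(\cdot+h)-u$ uniformly in the small parameter, and the equation then gives compactness in the other variable. The identity used in \cite{NY22}, following \cite{IORT23}, has flux $|\delta_hu|^3$. It is due to Goldman, Josien and Otto \cite{GJO15}, who used it to absorb the linear terms of the Kuramoto--Sivashinsky equation and related it to \cite{GP13}.

A direct estimate of the dispersive term in that identity costs $(1-\beta)/2$ derivatives, while the flux controls only $1/3$. To reach all kernels we use the identity with flux $(\delta_hu)^4$. This flux is the determinant from Tartar's compensated compactness argument \cite{Tar79}, which also underlies \cite{DOW04,LO18}. Our main observation is that the dispersive term then becomes a superposition of the quantities $\int(\delta_z\delta_yu)^3dx$, and that integration in $y$ produces a factor $z$. This factor removes the singularity of $k$, so no derivative is lost.

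We also describe the solutions. Under \eqref{beta} they satisfy an $L^\infty$ bound that is uniform for large times, together with a one-sided H\"older bound (Theorem \ref{thm:sup}). In particular, every singularity of a classical solution of the Whitham equation is a breaking wave. On the circle,
\[
\|u(t)\|_{L^2}\le C\big(\theta(1)+t^{-1}\big)
\]
for every datum (Theorem \ref{thm:ball}). Hence all large periodic waves break and lose energy, whatever their shape. Finally, periodic solutions have $\min\{\beta,\frac13\}$ derivatives in $L^3$ (Theorem \ref{thm:besov}). This exponent is sharp for the Whitham equation and for each of the fractional KdV equations above. We do not prove uniqueness after breaking.

Section \ref{sec:cpt} contains the increment estimates and the existence theorem. Section \ref{sec:reg} treats boundedness, loss of energy and the sharp exponent.

\section{Compactness of the viscous approximations}\label{sec:cpt}

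\subsection{Preliminaries}

Functions on $\T$ are identified with periodic functions on $\R$. We write $\|\cdot\|_p$ for the norm of $L^p(X)$, and integrals in $x$ are over $X$. For $h\in\R$, let
\[
\delta_hf(x)=f(x+h)-f(x),\qquad S_hf(x)=\int_0^h\big(f(x+y)-f(x-y)\big)\,dy .
\]
These operators commute with each other and with $\cL$. For $0<h\le1$,
\begin{equation}\label{S}
\partial_xS_hf=\delta_hf+\delta_{-h}f,\qquad \|S_hf\|_\infty\le2\min\{h^{1/2}\|f\|_2,\ h\|f\|_\infty\}.
\end{equation}
Expanding the cube and translating gives $\int(\delta_yf)^3dx=3\int f(x)^2(f(x+y)-f(x-y))\,dx$. Therefore
\begin{equation}\label{cube}
\int_0^h\!\!\int(\delta_yf)^3\,dx\,dy=3\int f^2\,S_hf\,dx .
\end{equation}

The operator $\cL$ is the Fourier multiplier with symbol $2i\int_0^\infty k(z)\sin(z\xi)\,dz$, whose modulus is at most $2\theta(1)(1+|\xi|)$. It is skew-adjoint, so it drops out of all $H^s$ energy estimates, and the standard local theory is that of Burgers' equation (see \cite{LPS14,KLPS18}). Namely, for $u_0\in H^s$ with $s>\frac32$, there is a unique maximal solution $w\in C([0,T^*);H^s)$. It conserves the $L^2$ norm, and $T^*<\infty$ implies $\int_0^{T^*}\|\partial_xw\|_\infty dt=\infty$. We call $w$ the \emph{classical solution}.

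Fix an even mollifier $\rho\ge0$ supported in $[-1,1]$, and let $\rho_h=h^{-1}\rho(\cdot/h)$. For $0<\e\le1$, we denote by $u^\e$ the solution of
\begin{equation}\label{visc}
\partial_tu+u\,\partial_xu+\cL u=\e\,\partial_x^2u
\end{equation}
with datum $\rho_\e*u_0$. By a \emph{smooth solution} of \eqref{visc} we mean one in $C^1([0,\infty);H^m)$ for all $m$, with mean zero if $X=\T$. Smooth solutions satisfy
\begin{equation}\label{energy}
\|u(t_1)\|_2^2+2\e\int_{t_0}^{t_1}\|\partial_xu\|_2^2\,dt=\|u(t_0)\|_2^2 .
\end{equation}
The solution $u^\e$ exists and is smooth by the usual argument for the viscous Burgers equation. Indeed, $e^{-t\cL}$ is unitary on each $H^m$, so $\|e^{t(\e\partial_x^2-\cL)}\partial_xf\|_2\le C_\e t^{-3/4}\|f\|_1$. Duhamel's formula gives existence and persistence of regularity for a time depending only on $\e$ and the $L^2$ norm, and \eqref{energy} allows one to iterate.

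We use the following form of the Howarth--K\'arm\'an--Monin identity. The choice $F(v)=\frac12|v|v$ is the one in \cite{GJO15,IORT23,NY22}. Balance laws for general functions of the increment are familiar in Burgers turbulence; see \cite{EV00}.

\begin{lemma}\label{lem:hkm}
Let $F\in C^2(\R)$ with $F(0)=F'(0)=0$, and define $G$ by $G(0)=0$ and $G'(v)=vF'(v)-F(v)$. Let $u$ be a smooth solution of \eqref{visc} and put $\eta=\e\partial_x^2u-\cL u$. Then, for $h>0$,
\begin{equation}\label{hkm}
\frac{d}{dt}\int_0^h\!\!\int F(\delta_yu)\,dx\,dy+\int G(\delta_hu)\,dx=\int_0^h\!\!\int F'(\delta_yu)\,\delta_y\eta\,dx\,dy .
\end{equation}
\end{lemma}

\begin{proof}
The function $v(t,x,y)=\delta_yu(t,x)$ satisfies
\[
\partial_tv+u\,\partial_xv+v\,\partial_yv=\delta_y\eta,\qquad \partial_xu=\partial_yv-\partial_xv .
\]
Multiply the first equation by $F'(v)$ and integrate in $x$. By the second equation,
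\[
\int u\,\partial_xF(v)\,dx=-\int F(v)\,\partial_xu\,dx=-\int F(v)\,\partial_yv\,dx .
\]
Hence $\partial_t\int F(v)\,dx+\partial_y\int G(v)\,dx=\int F'(v)\delta_y\eta\,dx$. Integrate over $y\in(0,h)$, and note that $v=0$ at $y=0$.
\end{proof}

The contribution of $\cL$ to \eqref{hkm} involves only the third derivative of $F$.

\begin{lemma}\label{lem:trap}
Let $F$ be as above, with $F''$ Lipschitz, and let $v\in H^1(X)$. Then
\begin{equation}\label{trap}
\int F'(v)\,\cL v\,dx=\int_0^\infty k(z)\int R\big(v(x),v(x+z)\big)\,dx\,dz,
\end{equation}
where $R(p,q)=\int_p^q(r-p)(q-r)F'''(r)\,dr$. In particular $|R(p,q)|\le\frac16\|F'''\|_\infty|q-p|^3$, and $R(p,q)=\frac16(q-p)^3$ when $F(v)=\frac16v^3$.
\end{lemma}

\begin{proof}
Since $\|\delta_zv\|_2\le2\min\{z,1\}\|v\|_{H^1}$, we may exchange the integrals in $x$ and $z$. Write $v^z=v(\cdot+z)$. A translation gives
\[
\int F'(v)(v^z-v^{-z})\,dx=\int\big(F'(v)+F'(v^z)\big)(v^z-v)\,dx .
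\]
Two integrations by parts show that $R(p,q)=(F'(p)+F'(q))(q-p)-2(F(q)-F(p))$. As $\int(F(v^z)-F(v))\,dx=0$, we obtain \eqref{trap}.
\end{proof}

\subsection{Increment and $L^4$ estimates}\label{sec:incr}

Let $u$ be a smooth solution of \eqref{visc}. Fix an interval $I=(t_0,t_0+T)$ with $t_0\ge0$, and set
\begin{gather*}
E=\|u(t_0)\|_2^2,\qquad m_p(h)=\sup_{0<y\le h}\|\delta_yu\|_{L^p(I\times X)},\\
\Gamma(h)=\sup_{t\in I}\,\min\{h^{1/2}\|u(t)\|_2,\ h\|u(t)\|_\infty\}.
\end{gather*}
By \eqref{energy}, $\Gamma(h)\le(hE)^{1/2}$. The next lemma is the central estimate.

\begin{lemma}\label{lem:main}
For $0<h\le1$,
\begin{equation}\label{main}
m_4(h)^4\le48\,\Gamma(h)E+16\,\theta(h)\,m_3(h)^3 .
\end{equation}
\end{lemma}

\begin{proof}
Take $F(v)=\frac16v^3$ in Lemma \ref{lem:hkm}, so that $G(v)=\frac1{12}v^4$. By \eqref{cube}, the functional differentiated in \eqref{hkm} is
\[
P(u)=\frac16\int_0^h\!\!\int(\delta_yu)^3\,dx\,dy=\frac12\int u^2S_hu\,dx .
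\]
By \eqref{S} and \eqref{energy}, $|P(u(t))|\le\Gamma(h)E$ on $\overline I$. Using Lemma \ref{lem:trap}, we write \eqref{hkm} as
\begin{equation}\label{quartic}
\frac{d}{dt}P(u)+\frac1{12}\int(\delta_hu)^4\,dx=-\frac16\int_0^\infty k(z)A(z)\,dz+\e V,
\end{equation}
where
\[
A(z)=\int_0^h\!\!\int(\delta_z\delta_yu)^3\,dx\,dy,\qquad V=\frac12\int_0^h\!\!\int(\delta_yu)^2\,\delta_y\partial_x^2u\,dx\,dy .
\]

We first estimate $A$. Since $\|\delta_z\delta_yu\|_3\le2\|\delta_yu\|_3$, we have $\int_I|A(z)|\,dt\le8h\,m_3(h)^3$ for all $z$. For $z\le h$ we instead apply \eqref{cube} to $f=\delta_zu$. By \eqref{S},
\[
A(z)=3\int(\delta_zu)^2\,\delta_zS_hu\,dx=3\int_0^z\!\!\int(\delta_zu)^2(x)\,(\delta_hu+\delta_{-h}u)(x+r)\,dx\,dr .
\]
H\"older's inequality gives $\int_I|A(z)|\,dt\le6z\,m_3(h)^3$. The two bounds together yield
\begin{equation}\label{disp}
\frac16\int_I\int_0^\infty|k(z)A(z)|\,dz\,dt\le\frac43\,\theta(h)\,m_3(h)^3 .
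\end{equation}

Next, $V$ is the derivative of $P$ at $u$ in the direction $\partial_x^2u$. With $Z=S_hu$, the second formula for $P$ gives
\[
V=\int\Big(u\,\partial_x^2u\,Z+\frac12u^2\partial_x^2Z\Big)dx=-\int(\partial_xu)^2Z\,dx-2\int u\,\partial_xu\,\partial_xZ\,dx .
\]
Expanding the square, integrating by parts and translating, we find
\[
\int\partial_xu\,(\delta_hu)^2dx=-2\int u\,\partial_xu\,\big(u(x+h)+u(x-h)\big)\,dx=-2\int u\,\partial_xu\,\partial_xZ\,dx .
\]
Consequently
\[
|V|\le\|Z\|_\infty\|\partial_xu\|_2^2+\|\partial_xu\|_2\|\delta_hu\|_2\|\delta_hu\|_\infty .
\]
The product $\|\delta_hu\|_2\|\delta_hu\|_\infty$ is at most $2\|u\|_2\cdot h^{1/2}\|\partial_xu\|_2$, and also at most $h\|\partial_xu\|_2\cdot2\|u\|_\infty$. Thus $|V|\le4\Gamma(h)\|\partial_xu\|_2^2$, and \eqref{energy} gives $\e\int_I|V|\,dt\le2\Gamma(h)E$.

Integrating \eqref{quartic} over $I$, we obtain
\[
\frac1{12}\|\delta_hu\|_{L^4(I\times X)}^4\le4\Gamma(h)E+\frac43\theta(h)m_3(h)^3 .
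\]
The right side is nondecreasing in $h$, so \eqref{main} follows.
\end{proof}

\begin{lemma}\label{lem:L4}
There is a universal constant $C_1$ such that, for $0<h\le1$,
\begin{gather}
m_4(h)^4\le C_1\big(h^{1/2}E^{3/2}+TE\,\theta(h)^2\big),\label{modulus}\\
\|u\|_{L^4(I\times X)}\le m_4(1)+T^{1/4}E^{1/2}.\label{L4}
\end{gather}
If $X=\T$, then also
\begin{equation}\label{torus}
m_4(h)^4\le C_1\big(\Gamma(h)E+T\theta(h)^4\big),\qquad\|u\|_{L^4(I\times\T)}\le m_4(1).
\end{equation}
\end{lemma}

\begin{proof}
All the quantities are finite because $u$ is smooth. By the Cauchy--Schwarz inequality,
\[
m_3^3\le m_2m_4^2\le2(TE)^{1/2}m_4^2 .
\]
We insert this in \eqref{main} and absorb the last term by Young's inequality to get \eqref{modulus}. On $\T$ we use $m_3^3\le T^{1/4}m_4^3$ instead, which gives the first bound in \eqref{torus}.

Let $\bar u(t,x)=\int_0^1u(t,x+y)\,dy$. Then $\|u-\bar u\|_{L^4(I\times X)}\le m_4(1)$. Both $\|\bar u(t)\|_2$ and $\|\bar u(t)\|_\infty$ are at most $E^{1/2}$, and $\bar u=0$ when $X=\T$. This proves the remaining bounds.
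\end{proof}

\subsection{Compactness and global existence}

\begin{definition}\label{def:weak}
A \emph{dissipative weak solution} of \eqref{eq} is a weakly continuous map $u:[0,\infty)\to L^2(X)$ with the following properties.
\begin{enumerate}
\item[(i)] $u(0)=u_0$, $\|u(t)\|_2\le\|u_0\|_2$ for all $t$, and $u\in L^4((0,T)\times X)$ for all $T$.
\item[(ii)] For every $\varphi\in C_c^\infty((0,\infty)\times X)$,
\begin{equation}\label{weak}
\iint\Big(u\,\partial_t\varphi+\frac12u^2\partial_x\varphi+u\,\cL\varphi\Big)dx\,dt=0 .
\end{equation}
\item[(iii)] For every such $\varphi\ge0$,
\begin{equation}\label{local}
\iint\Big(\frac{u^2}2\partial_t\varphi+\frac{u^3}3\partial_x\varphi\Big)dx\,dt+\int_0^\infty k(z)\iint u(t,x)u(t,x+z)\,\delta_z\varphi\,dx\,dt\,dz\ge0 .
\end{equation}
\end{enumerate}
\end{definition}

Inequality \eqref{local} is the weak form of $\partial_t\frac12u^2+\partial_x\frac13u^3+u\cL u\le0$. Its last term converges because $|\delta_z\varphi|\le C_\varphi\min\{z,1\}$. Weak continuity and (i) imply that $u(t)\to u_0$ strongly in $L^2$ as $t\to0$.

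\begin{proposition}\label{prop:cpt}
Assume \eqref{theta} and let $u_0\in L^2(X)$. Then $\{u^\e\}_{0<\e\le1}$ is bounded in $L^4((0,T)\times X)$ and precompact in $L^4((0,T)\times Q)$, for every $T>0$ and every compact $Q\subset X$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:L4} with $I=(0,T)$, so that $E\le\|u_0\|_2^2$. Boundedness follows from \eqref{modulus} and \eqref{L4}. Since $\theta(h)\to0$, \eqref{modulus} also gives
\begin{equation}\label{unif}
\sup_\e\|u^\e-\rho_h*u^\e\|_{L^4((0,T)\times X)}\longrightarrow0\qquad\text{as }h\to0 .
\end{equation}
By \eqref{visc}, \eqref{energy} and the embedding $L^1\subset H^{-1}$, the derivatives $\partial_tu^\e$ are bounded in $L^\infty(0,\infty;H^{-2})$. For fixed $h$, the functions $\rho_h*u^\e$ are therefore uniformly bounded and uniformly Lipschitz in $(t,x)$. They are precompact in $C([0,T]\times Q)$ by the Arzel\`a--Ascoli theorem. With \eqref{unif}, this shows that $\{u^\e\}$ is totally bounded in $L^4((0,T)\times Q)$.
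\end{proof}

\begin{theorem}\label{thm:exist}
Let $X=\R$ or $\T$, assume \eqref{theta}, and let $u_0\in L^2(X)$. Every sequence $\e_n\to0$ has a subsequence along which
\[
u^{\e_n}\to u\ \text{ in }L^4_{\rm loc}([0,\infty)\times X),\qquad u^{\e_n}(t)\rightharpoonup u(t)\ \text{ in }L^2(X)\text{ for every }t\ge0,
\]
where $u$ is a dissipative weak solution of \eqref{eq}. If $u_0\in H^s$ with $s>\frac32$, then $u$ coincides with the classical solution on $[0,T^*)$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:cpt} and a diagonal argument give the strong convergence and the $L^4$ bound. For $\psi\in C_c^\infty(X)$, the functions $t\mapsto\int u^\e\psi\,dx$ are uniformly Lipschitz. Together with \eqref{energy}, this gives weak convergence at every time to a weakly continuous representative of $u$, which satisfies (i). Since $\cL\varphi\in L^2$, we can pass to the limit in \eqref{visc} to obtain \eqref{weak}.

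For (iii), multiply \eqref{visc} by $\varphi u^\e$ and use the identity
\[
\int\varphi f\,\cL f\,dx=-\int_0^\infty k(z)\int f(x)f(x+z)\,\delta_z\varphi(x)\,dx\,dz,\qquad f\in H^1 .
\]
The left side of \eqref{local}, evaluated at $u^\e$, then equals
\[
\e\iint\varphi\,(\partial_xu^\e)^2\,dx\,dt-\frac\e2\iint(u^\e)^2\partial_x^2\varphi\,dx\,dt\ \ge\ -C_\varphi\,\e\|u_0\|_2^2 .
\]
The local terms converge. The integral multiplying $k(z)$ converges for each $z$ and is bounded by $C_\varphi\min\{z,1\}\|u_0\|_2^2$. Dominated convergence gives \eqref{local}.

Finally, let $w$ be the classical solution and put $d=u^\e-w$. Since $\cL$ is skew-adjoint,
\[
\frac{d}{dt}\|d\|_2^2=-\int d^2\,\partial_xw\,dx-2\e\int\partial_xu^\e\,(\partial_xu^\e-\partial_xw)\,dx\le\|\partial_xw\|_\infty\|d\|_2^2+\frac\e2\|\partial_xw\|_2^2 .
\]
By Gronwall's inequality, $u^\e(t)\to w(t)$ in $L^2$ for every $t<T^*$.
\end{proof}

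We call any limit given by Theorem \ref{thm:exist} a \emph{vanishing viscosity solution}.

\begin{remark}
No sign or smoothness of $k$ was used. For the kernels $z^{-2-\alpha}$, condition \eqref{theta} holds exactly when $-1<\alpha<0$. The argument says nothing about the fractional KdV equation with $0<\alpha\le\frac12$.
\end{remark}

\section{Regularity and dissipation}\label{sec:reg}

\subsection{Pointwise bounds}

The function $S_hu$ that appeared in Lemma \ref{lem:main} is a second difference of a primitive of $u$, and this primitive solves a forced Hamilton--Jacobi equation. The next lemma is a maximum principle version of the classical semiconcavity estimate for such equations (see \cite{CS04}).

\begin{lemma}\label{lem:semi}
Let $u$ be a smooth solution of \eqref{visc}, let $0<\tau\le t$, and suppose that $|u|\le M$ on $[t-\tau,t]\times X$. Then, for all $h>0$ and $x\in X$,
\[
S_hu(t,x)\le\frac{h^2}\tau+8\tau M\theta(h).
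\]
\end{lemma}

\begin{proof}
Let $Z(s,x,y)=S_yu(s,x)$ and $u_\pm=u(s,x\pm y)$. Then $\partial_xZ=u_++u_--2u$ and $\partial_yZ=u_+-u_-$, so
\[
S_y(u\,\partial_xu)=\frac12(u_+^2+u_-^2)-u^2=u\,\partial_xZ+\frac14(\partial_xZ)^2+\frac14(\partial_yZ)^2 .
\]
For $s\in[t-\tau,t]$ and $0\le y\le h$, we have $|Z|\le2hM$ and $|\partial_xZ|\le4M$. Hence
\[
|Z(s,x+z,y)-Z(s,x-z,y)|\le8M\min\{z,h\},
\]
and so $|\cL Z|\le8M\theta(h)$. Applying $S_y$ to \eqref{visc} gives
\[
\partial_sZ+u\,\partial_xZ-\e\,\partial_x^2Z\le-\frac14(\partial_yZ)^2+8M\theta(h).
\]
Put $c=h/\tau$ and $Y(s,x)=Z(s,x,c(s-t+\tau))$. Since $cp-\frac14p^2\le c^2$ for all $p\in\R$,
\[
\partial_sY+u\,\partial_xY-\e\,\partial_x^2Y\le c^2+8M\theta(h),\qquad Y(t-\tau,\cdot)=0 .
\]
The functions $Y$ and $u$ are bounded, so the maximum principle gives $Y(t,x)\le\tau(c^2+8M\theta(h))$.
\end{proof}

Bounds of the following kind were proved in \cite{BN14,MX23} for operators $\cL$ that are bounded on $L^2$.

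\begin{theorem}\label{thm:sup}
Assume \eqref{beta}. Let $u$ be a smooth solution of \eqref{visc} or a vanishing viscosity solution, and set
\[
B(t)=t^{-1/3}\|u(0)\|_2^{2/3}+\big(\Lambda\|u(0)\|_2^{2\beta}\big)^{1/(1+2\beta)} .
\]
There is $C=C(\beta)$ such that, for all $t,h>0$ and almost every $x$,
\begin{equation}\label{sup}
|u(t,x)|\le CB(t),\qquad u(t,x+h)-u(t,x)\le C\Big(\frac ht+\big(\Lambda B(t)h^\beta\big)^{1/2}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Both inequalities are preserved under weak $L^2$ convergence, so we may assume that $u$ is smooth. We may also assume that $e_0=\|u(0)\|_2>0$. Fix $t>0$ and put
\[
M=\sup_{t/2\le s\le t}\|u(s)\|_\infty,\qquad\Omega(h)=\frac ht+(M\Lambda h^\beta)^{1/2}.
\]
We claim that $S_hu(t,\cdot)\le9h\,\Omega(h)$. This is trivial if $M=0$. Otherwise it follows from Lemma \ref{lem:semi} with $\tau=\min\{t/2,\ h(M\Lambda h^\beta)^{-1/2}\}$.

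Let $a_h^+(x)$ and $a_h^-(x)$ be the averages of $u(t,\cdot)$ over $[x,x+h]$ and $[x-h,x]$. Then
\[
a^+_{2h}(x)-a^+_h(x)=\frac{S_hu(t,x+h)}{2h},\qquad a^-_h(x)-a^-_{2h}(x)=\frac{S_hu(t,x-h)}{2h}.
\]
We sum these identities over the scales $2^{-j}h$, $j\ge1$. Since $\Omega(2^{-j}h)\le2^{-j\beta/2}\Omega(h)$, we get
\begin{equation}\label{avg}
a_h^+(x)-C\Omega(h)\le u(t,x)\le a_h^-(x)+C\Omega(h).
\end{equation}
As $a_h^-(x+h)=a_h^+(x)$, it follows that
\begin{equation}\label{onesided}
\delta_hu(t,x)\le2C\Omega(h).
\end{equation}

We have $|a_h^\pm|\le h^{-1/2}e_0$ for all $h>0$; on $\T$ with $h>1$ this uses the zero mean. By \eqref{avg} and Young's inequality,
\[
\|u(t)\|_\infty\le h^{-1/2}e_0+C\Big(\frac ht+\Lambda h^\beta\Big)+\frac M4 .
\]
The choice $h=\min\{(e_0t)^{2/3},(e_0/\Lambda)^{2/(1+2\beta)}\}$ gives
\[
\|u(t)\|_\infty\le CB(t)+\frac14\sup_{t/2\le s\le t}\|u(s)\|_\infty .
\]
For $T<\infty$, the quantity $N=\sup_{0<t\le T}\|u(t)\|_\infty/B(t)$ is finite because $u$ is smooth. Since $B(s)\le2B(t)$ for $s\ge t/2$, we obtain $N\le C+N/2$. This proves the first bound in \eqref{sup}. The second then follows from \eqref{onesided}.
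\end{proof}

\begin{corollary}\label{cor:break}
Assume \eqref{beta}, and let $w$ be a classical solution with $T^*<\infty$. Then
\[
\sup_{t<T^*}\|w(t)\|_\infty<\infty,\qquad\limsup_{t\to T^*}\|\partial_xw(t)\|_\infty=\infty .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:exist}, $w$ is the restriction of a vanishing viscosity solution. It is bounded on $[T^*/2,T^*)$ by \eqref{sup}, and on $[0,T^*/2]$ by continuity. The second assertion follows from the continuation criterion.
\end{proof}

\begin{remark}
The one-sided bound in \eqref{sup} excludes upward jumps, as Oleinik's inequality does for Burgers' equation. We do not claim that its exponent $\beta/2$ is optimal.
\end{remark}

\subsection{Loss of energy and the sharp Besov exponent}

From now on $X=\T$. The viscous energy identity does not show whether any energy is lost in the limit $\e\to0$. The quartic flux does, because it has higher degree than the other terms in \eqref{quartic}. This use of the Burgers term as a damping follows the work \cite{GO05,GJO15} on the Kuramoto--Sivashinsky equation.

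\begin{theorem}\label{thm:ball}
Assume \eqref{theta}. There is a universal constant $C_0$ such that every smooth solution of \eqref{visc} on $\T$, and every vanishing viscosity solution on $\T$, satisfies
\begin{equation}\label{ball}
\|u(t)\|_2\le C_0\Big(\theta(1)+\frac1t\Big)\qquad\text{for all }t>0 .
\end{equation}
\end{theorem}

\begin{proof}
By weak lower semicontinuity, it suffices to consider smooth solutions. The function $e(t)=\|u(t)\|_2$ is nonincreasing, so \eqref{torus} with $h=1$ gives
\[
T\,e(t_0+T)^4\le\|u\|_{L^4(I\times\T)}^4\le C_1\big(e(t_0)^3+T\theta(1)^4\big).
\]
Let $\lambda>0$ satisfy $\lambda^4\ge2C_1\theta(1)^4$. Taking $T=16C_1/\lambda$, we see that
\[
e(t_0)\le2\lambda\quad\Longrightarrow\quad e(t_0+16C_1/\lambda)\le\lambda .
\]
Choose $n\ge1$ with $e(0)\le2^n\lambda$, and apply this implication successively at the levels $2^{n-1}\lambda,\dots,2\lambda,\lambda$. The total time used is less than $32C_1/\lambda$, so $e(32C_1/\lambda)\le\lambda$. Now take $\lambda=\max\{(2C_1)^{1/4}\theta(1),\ 32C_1/t\}$.
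\end{proof}

\begin{corollary}\label{cor:anom}
Assume \eqref{theta}, and let $u_0\in L^2(\T)$ satisfy $\|u_0\|_2>4C_0\theta(1)$. Put $t_*=4C_0/\|u_0\|_2$. Then
\[
\liminf_{\e\to0}\ 2\e\int_0^{t_*}\|\partial_xu^\e\|_2^2\,dt\ge\frac34\|u_0\|_2^2 .
\]
If in addition $u_0\in H^s$ with $s>\frac32$, then $T^*\le t_*$.
\end{corollary}

\begin{proof}
At time $t_*$, the right side of \eqref{ball} is at most $\frac12\|u_0\|_2$. The first claim follows from \eqref{energy}. The second follows from Theorem \ref{thm:exist}, since classical solutions conserve the $L^2$ norm.
\end{proof}

We now determine how much regularity the solutions gain. At scale $h$, dispersion competes with the nonlinearity for increments of size $h^\beta$. This suggests choosing $F$ cubic below that size and of the form $|v|v$ above it.

\begin{theorem}\label{thm:besov}
Assume \eqref{beta} and let $\sigma=\min\{\beta,\frac13\}$. For $0<t_0<t_1$, every vanishing viscosity solution on $\T$ satisfies
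\begin{equation}\label{besov}
\sup_{0<h\le1}h^{-\sigma}\|\delta_hu\|_{L^3((t_0,t_1)\times\T)}\le C(\beta,\Lambda,t_0,t_1),
\end{equation}
with a constant independent of $u_0$. The exponent is sharp in the following sense.
\begin{enumerate}
\item[(a)] If $\|u_0\|_2>C_0\theta(1)$, then there are $0<t_0<t_1$ such that
\[
\limsup_{h\to0}h^{-1/3}\|\delta_hu\|_{L^3((t_0,t_1)\times\T)}>0 .
\]
\item[(b)] If $\cL=\pm\partial_x|D|^{-\beta}$, then \eqref{besov} fails for every exponent larger than $\beta$, even among global classical solutions with $\|u_0\|_2\le1$.
\end{enumerate}
\end{theorem}

\begin{remark}
For the Whitham equation $\sigma=\frac13$, which is the exponent for Burgers' equation \cite{GP13} and for the smectic energy \cite{NY22}. When $\beta>\frac14$, the proof also allows $t_0=0$, with a constant depending on $\|u_0\|_2$; see \eqref{Nbound}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:besov}]
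It suffices to prove \eqref{besov} for smooth solutions of \eqref{visc}. We use the notation of Section \ref{sec:incr}, with $I=(t_0,t_1)$. Apply Theorem \ref{thm:ball} at time $t_0/2$, and then Theorem \ref{thm:sup} with $t_0/2$ as initial time. This bounds $E$ and $M=\|u\|_{L^\infty(I\times\T)}$ in terms of $\beta$, $\Lambda$ and $t_0$.

Suppose first that $\beta\le\frac14$. Since $\Gamma(h)\le hM$, \eqref{torus} gives
\[
m_4(h)^4\le C_1\big(hME+T\Lambda^4h^{4\beta}\big)\le C_1\big(ME+T\Lambda^4\big)h^{4\beta},
\]
and \eqref{besov} follows from H\"older's inequality.

Now suppose that $\beta>\frac14$, so that $3\sigma+\beta>1$. For $a>0$, define $F$ by
\[
F(0)=F'(0)=0,\qquad F''(v)=\max\{-1,\min\{v/a,1\}\}.
\]
Then $|F(v)|\le\frac12v^2$, $|F''|\le1$ and $|F'''|\le1/a$. Moreover $G(0)=G'(0)=0$ and $G''(v)=vF''(v)\ge(|v|-a)_+$, so $G(v)\ge\frac16(|v|-a)_+^3$.

Integrate \eqref{hkm} over $I$. Each of the two boundary terms has modulus at most $2hE$. After an integration by parts, the viscous term is bounded by
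\[
\e\int_I\int_0^h\|\delta_y\partial_xu\|_2^2\,dy\,dt\le2hE .
\]
For the dispersive term we use Lemma \ref{lem:trap}, together with $\|\delta_z\delta_yu\|_{L^3(I\times\T)}\le2m_3(\min\{z,h\})$ for $y\le h$. The result is
\begin{equation}\label{trunc}
\int_I\!\int(|\delta_hu|-a)_+^3\,dx\,dt\le36hE+\frac{8h}a\int_0^\infty|k(z)|\,m_3(\min\{z,h\})^3\,dz .
\end{equation}
Let $N$ be the left side of \eqref{besov}. It is finite because $u$ is smooth, and $m_3(r)\le Nr^\sigma$ for $r\le1$. Since $\int_r^\infty|k|\le\theta(r)/r\le\Lambda r^{\beta-1}$,
\[
\int_0^\infty|k(z)|\min\{z,h\}^{3\sigma}dz=3\sigma\int_0^hr^{3\sigma-1}\int_r^\infty|k(z)|\,dz\,dr\le\frac{3\sigma\Lambda\,h^{3\sigma+\beta-1}}{3\sigma+\beta-1}.
\]
We insert this in \eqref{trunc} and use $|v|^3\le4a^3+4(|v|-a)_+^3$. For a constant $C_2=C_2(\beta)$, we obtain
\[
\|\delta_hu\|_{L^3(I\times\T)}^3\le4Ta^3+144hE+C_2\frac{\Lambda h^\beta}{a}N^3h^{3\sigma}.
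\]
Choose $a=2C_2\Lambda h^\beta$, divide by $h^{3\sigma}$, and take the supremum over $0<h\le1$. The last term becomes $N^3/2$ and can be absorbed. Hence
\begin{equation}\label{Nbound}
N^3\le C(\beta)\big(T\Lambda^3+E\big),
\end{equation}
which proves \eqref{besov}.

For (a) we use the commutator argument of Constantin, E and Titi \cite{CET94}. Suppose that the limit superior vanishes for all $0<t_0<t_1$, and let $u_h=\rho_h*u$. By \eqref{weak}, $u_h$ is Lipschitz in time with values in $L^2$. As $\cL$ is skew-adjoint and commutes with convolution,
\[
\|u_h(t_1)\|_2^2-\|u_h(t_0)\|_2^2=\int_I\!\int\big(\rho_h*u^2-u_h^2\big)\,\partial_xu_h\,dx\,dt .
\]
Here
\[
\rho_h*u^2-u_h^2=\int\rho_h(y)(\delta_yu)^2dy-(u_h-u)^2,\qquad\partial_xu_h=\int\rho_h'(y)\,\delta_{-y}u\,dy .
\]
The energy difference is thus at most $Ch^{-1}m_3(h)^3$ in modulus, and this tends to zero. So $\|u(t)\|_2$ is constant on $(0,\infty)$. By strong continuity at $t=0$, it equals $\|u_0\|_2$. This contradicts \eqref{ball} for large $t$.

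For (b), the reflection $u\mapsto-u(t,-x)$ changes the sign of $\cL$, so we take $\cL=\partial_x|D|^{-\beta}$. We construct a travelling wave as in \cite{EK09}. On the space of even, mean zero functions in $H^2(\T)$, consider
\[
-cU+|D|^{-\beta}U+\frac12\Big(U^2-\int U^2dx\Big)=0 .
\]
At $U=0$ and $c=(2\pi)^{-\beta}$, the linearization $-c+|D|^{-\beta}$ has kernel spanned by $\cos2\pi x$, and its range is the orthogonal complement of this function. The derivative of the linearization in $c$ maps $\cos2\pi x$ outside that range. These are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR71}, which provides a solution $(c,U)$ with $U\ne0$.

For every integer $n\ge1$, the function
\[
u_n(t,x)=n^{-\beta}U\big(n(x-n^{-\beta}ct)\big)
\]
is then a global classical solution, and hence a vanishing viscosity solution by Theorem \ref{thm:exist}. Its $L^2$ norm tends to zero as $n\to\infty$. Fix $h_0\in(0,1)$ with $\delta_{h_0}U\ne0$. For $\sigma'>\beta$,
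\[
(h_0/n)^{-\sigma'}\|\delta_{h_0/n}u_n\|_{L^3(I\times\T)}=n^{\sigma'-\beta}\,h_0^{-\sigma'}T^{1/3}\|\delta_{h_0}U\|_3\longrightarrow\infty .\qedhere
\]
\end{proof}

\end{document}
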